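\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,mathrsfs,amsthm,amssymb,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{prop}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Env}{\mathscr E}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Nonconvex HJ equations in 1d dynamic random media]{Stochastic homogenization of nonconvex\\ and possibly degenerate viscous HJ equations\\ in 1d dynamic random media}
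\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove homogenization for viscous Hamilton-Jacobi equations in one space dimension whose coefficients are stationary and ergodic in space and time. The Hamiltonian is superlinear, with no restriction on its shape or on its rate of growth. The diffusion coefficient may vanish anywhere, and no mixing is required. The other assumptions are regularity conditions that make the Cauchy problem well posed. An example shows that linear growth is not enough, whereas coercivity suffices if the coefficients do not depend on time.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the limit as $\eps\to0^+$ of the Hamilton-Jacobi (HJ) equation
\begin{equation}\label{eq:eps}
\partial_tu^\eps=\eps\,a\Big(\frac t\eps,\frac x\eps,\omega\Big)\partial^2_{xx}u^\eps+H\Big(\frac t\eps,\frac x\eps,\partial_xu^\eps,\omega\Big)\qquad\text{in }(0,+\infty)\times\R,
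\end{equation}
where $a\ge0$ and $H$ are stationary and ergodic under the translations of the $(t,x)$-plane. We show that \eqref{eq:eps} homogenizes if $H$ is superlinear in the momentum and the equation preserves Lipschitz continuity over finite times, see Theorem \ref{thm:main}. The result covers, for instance, $H=G(p)+V(t,x,\omega)$ with $G$ any continuous superlinear function and $V$ any bounded, uniformly continuous potential. The inviscid case $a\equiv0$ is included.\smallskip

Most of the literature concerns media that do not depend on time. In any space dimension, convex Hamiltonians were treated in \cite{Sou99,RT} for first order equations and in \cite{LS05,KRV} for viscous ones. Without convexity, homogenization may fail in dimension $d\ge2$ \cite{Zil,FS,FFZ}, and in the viscous case this happens even for quasiconvex Hamiltonians \cite{Jin}.

In dimension one, the time-independent theory is by now essentially complete. The inviscid equation was settled in \cite{ATY,Gao}. For the viscous one, the works \cite{DK17,KYZ,DK22,Y21,DKY} handle increasingly general Hamiltonians under structural conditions on $H$ or on the medium. Our starting point is the paper \cite{Da} by Davini, which allows $a\ge0$ and proves homogenization for $H=G(p)+V(x,\omega)$, with $G$ quasiconvex of power growth and $(a,V)$ subject to a scaled hill condition. General quasiconvex Hamiltonians with a diffusion that vanishes somewhere were then treated in \cite{Db}, and general nonconvex ones with $a>0$ by Davini \cite{Dc} and by Kosygina and Yilmaz \cite{KY25}. Very recently, Jin \cite{Jin} passed to the limit in these last results by a continuous dependence estimate, and obtained homogenization for all $a\ge0$ and all locally Lipschitz nonconvex Hamiltonians of superlinear power growth.

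In media that also vary in time, homogenization is known for convex Hamiltonians of superlinear power growth \cite{KV,Sch,JST}. To our knowledge, there was no theorem for general nonconvex Hamiltonians in space-time stationary ergodic media, even for $d=1$ and either $a\equiv0$ or $a\equiv1$. The one-dimensional methods just mentioned do not apply there, for two reasons. They rest on the fact that the cell problem is an ordinary differential equation, which is no longer true. They also use gradient bounds that are uniform in time, and such bounds fail already for $p^2/2+V(t,x)$, see \cite{KKS}.\smallskip

The aim of the present work is to settle the one-dimensional problem in dynamic media. We also show that superlinearity cannot be weakened to linear growth (Proposition \ref{prop:sharp}). This is in contrast with the time-independent case, where our proof needs only coercivity (Theorem \ref{thm:static}).

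Our strategy borrows from the theory of hydrodynamic limits of one-dimensional attractive particle systems without explicit invariant measures, due to Rezakhanlou \cite{Re} and to Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS06,BGRS14}. In the latter works, the flux is defined by invariant measures on a closed set of densities and is interpolated linearly elsewhere. A similar structure, with constant interpolation, appears in \cite{KY25}. Unlike in those settings, we have no uniform bound on the density (here, the gradient), and we do not know that stationary solutions are ordered. We replace the first by an interior gradient estimate, proved by following a nodal line in the spirit of \cite{An}. We replace the second by a minimization over ordered pairs of stationary solutions.\smallskip

Section \ref{sec:prel} contains the assumptions, the results and a plan of the proof. Section \ref{sec:det} is deterministic. In Section \ref{sec:stat} we construct and study solutions with stationary increments, and in Section \ref{sec:hom} we use them to prove homogenization. The counterexample is in Section \ref{sec:sharp}.

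\section{Preliminaries}\label{sec:prel}

\subsection{Assumptions and main results}

Let $(\tau_z)_{z\in\R^2}$ be a jointly measurable, measure preserving and ergodic action of $\R^2$ on a probability space $(\Omega,\mathcal F,\mathbb P)$. We write $z=(t,x)$. The coefficients are measurable and stationary, that is, $a(z,\omega)=a(0,\tau_z\omega)$ and $H(z,p,\omega)=H(0,p,\tau_z\omega)$. For $\eps=1$, and omitting $\omega$, equation \eqref{eq:eps} reads
\begin{equation}\label{eq:HJ}
\partial_tu=a(t,x)\,\partial^2_{xx}u+H(t,x,\partial_xu).
\end{equation}
The solutions of the two equations are related by $u^\eps(z)=\eps u(z/\eps)$. We assume the following for every $\omega$, with constants, functions and moduli independent of $\omega$.
\begin{itemize}
\item[(A)] $a:\R^2\to[0,1]$ is uniformly continuous, and $\sqrt{a(t,\cdot)}$ is $\kappa$--Lipschitz for every $t$.
\item[(H1)] $\alpha(|p|)\le H(z,p)\le\beta(|p|)$, where $\alpha,\beta:[0,+\infty)\to\R$ are nondecreasing and $\alpha(r)/r\to+\infty$ as $r\to+\infty$.
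\item[(H2)] $H$ is uniformly continuous on $\R^2\times[-R,R]$ for every $R>0$.
\item[(L)] For all $K,T>0$ there is $L(K,T)$ such that, for every $K$--Lipschitz $g$, equation \eqref{eq:HJ} has a continuous viscosity solution on $[0,T)\times\R$ with initial datum $g$ which is $L(K,T)$--Lipschitz in $x$.
\end{itemize}
Throughout, subsolutions and supersolutions are meant in the viscosity sense \cite{CIL}. They are upper and lower semicontinuous, respectively, and grow at most linearly in $x$, uniformly on bounded time intervals. Solutions are continuous.

\begin{theorem}\label{thm:main}
Assume (A), (H1), (H2) and (L). There exist a continuous function $\ol H:\R\to\R$, with $\alpha(|\theta|)\le\ol H(\theta)\le\beta(|\theta|)$, and an event of probability 1 on which the following holds. For every uniformly continuous $g:\R\to\R$, the unique solution $u^\eps$ of \eqref{eq:eps} with $u^\eps(0,\cdot)=g$ converges as $\eps\to0^+$, locally uniformly on $[0,+\infty)\times\R$, to the unique solution of
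\begin{equation}\label{eq:eff}
\partial_t\bar u=\ol H(\partial_x\bar u)\quad\text{in }(0,+\infty)\times\R,\qquad \bar u(0,\cdot)=g.
\end{equation}
\end{theorem}

Condition (L) is a well-posedness hypothesis of the type made in \cite{DK17,KY25}, except that the Lipschitz constant may grow arbitrarily fast with $T$. It follows from the usual regularity assumptions.

\begin{prop}\label{prop:L}
Assume (A), (H1), (H2). Then (L) holds in each of the following cases:
\begin{itemize}
\item[(a)] $|H(t,x,p)-H(t,y,p)|\le\kappa(1+|p|)|x-y|$;
\item[(b)] $\sqrt a$ is $\kappa$--Lipschitz on $\R^2$, and each $H(\cdot,p)$ is locally Lipschitz with $|\partial_tH|+|\partial_xH|\le\kappa(1+|H|)$ almost everywhere;
\item[(c)] $a$ and $H$ do not depend on $t$.
\end{itemize}
In case (c), one can take as $L(K,T)$ any $L>1$ such that $\inf_{|p|\ge L-1}H>\sup_{|p|\le K+1}H$, where the infimum and the supremum run over $x$ and $\omega$ too.
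\end{prop}

Case (b) contains the standard class in which $H$ grows like $|p|^\gamma$, $\gamma>1$, and is Lipschitz in $(t,x)$ with constant $C(1+|p|^\gamma)$. The next two results describe the role of superlinearity.

\begin{theorem}\label{thm:static}
If $a$ and $H$ do not depend on $t$, the conclusion of Theorem \ref{thm:main} holds under (A), (H2), and (H1) with the growth condition weakened to $\alpha(r)\to+\infty$.
\end{theorem}

\begin{prop}\label{prop:sharp}
There is a stationary ergodic, $1$--Lipschitz field $c:\R^2\times\Omega\to[1,2]$ such that \eqref{eq:eps} with $a\equiv0$ and $H=c(t,x,\omega)|p|$ does not homogenize.
\end{prop}

\begin{remark}
By Lemma \ref{lem:global} below, changing $H$ by at most $\delta$ in the uniform norm changes $u^\eps$ by at most $\delta t$. Hence the conclusion of Theorem \ref{thm:main} passes to uniform limits of Hamiltonians satisfying its hypotheses. Mollifying $V$ and using case (a), we obtain homogenization for $G(p)+V(t,x,\omega)$, with $G$ continuous and superlinear, $V$ bounded and uniformly continuous, and any $a$ satisfying (A).
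\end{remark}

\begin{remark}
Theorem \ref{thm:static} contains the homogenization statements of \cite{Da} and \cite[Theorem 1]{Jin}. It could also be deduced from the latter by approximation, so the main novelty here is the dependence on time. We obtain no rate of convergence, and no regularity of $\ol H$ beyond continuity. The description of $\ol H$ given in \cite{Da} does not extend to our setting, since quasiconvexity can be lost already in periodic media \cite{KY26}.
\end{remark}

\subsection{Plan of the proof and a reduction}

We write $u\preceq v$ if $v-u$ is nondecreasing in $x$. In one space dimension, this order is preserved by \eqref{eq:HJ}. The role of correctors is played by random solutions on $\R^2$ with stationary increments, defined on an extension of the probability space. An ergodic solution of this kind behaves at large scales like $\lambda t+\theta x$, but we do not claim that every slope $\theta$ occurs.

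Given $\theta$, we first use superlinearity to find an ergodic pair $u_-\preceq u_+$ with slopes $\theta_-<\theta<\theta_+$. Solutions trapped between $u_-$ and $u_+$ have Lipschitz scaling limits. The gradient of such a limit, averaged over any rectangle, is the mean gradient of some solution with stationary increments. Next we choose an ergodic pair $u_1\preceq u_2$ between $u_-$ and $u_+$, whose slopes enclose $\theta$ and are almost as close to each other as possible. Every ergodic solution between $u_1$ and $u_2$ then has nearly the same $(\theta,\lambda)$ as one of the two. Since two points always lie on a line, the scaling limits of solutions trapped between $u_1$ and $u_2$ almost solve a \emph{linear} transport equation. This identifies them, and the theorem follows by comparison.\smallskip

Adding a constant to $H$, and then decreasing $\alpha$ and increasing $\beta$, we assume from now on that $\alpha$ and $\beta$ are nonnegative, nondecreasing, convex and of class $C^1$. In particular $H\ge0$. The time-independent case reduces to the superlinear one as follows.

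\begin{proof}[Proof of Theorem \ref{thm:static}, given Theorem \ref{thm:main} and Proposition \ref{prop:L}]
Let time translations act trivially, and set $H^R:=H+((|p|-R)^+)^2$ for $R\in\N$. Theorem \ref{thm:main} applies to $H^R$ and gives an effective Hamiltonian $\ol H{}^R$. Given $K$, choose $L$ for $H$ as in Proposition \ref{prop:L}(c). The same $L$ works for every $H^R$ with $R\ge L$. For such $R$, the solutions with $K$--Lipschitz data therefore solve the original equation. They are its only solutions, by Lemma \ref{lem:global}, which does not use superlinearity. Taking linear data, we see that $\ol H:=\ol H{}^R$ on $[-K,K]$ does not depend on $R\ge L$. The solution of \eqref{eq:eff} with $K$--Lipschitz datum is $K$--Lipschitz in $x$, so it only sees $\ol H$ on $[-K,K]$. This proves the result for Lipschitz $g$. The general case follows by uniform approximation of $g$ and comparison.
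\end{proof}

\section{Deterministic viscous HJ equations}\label{sec:det}

In this section $\omega$ is fixed. A solution on $[s,+\infty)\times\R$ is called \emph{Lipschitz} if it is Lipschitz in $x$ on every strip $[s,T]\times\R$. A solution is called \emph{regular} if it is Lipschitz in $x$ on every compact subset of the interior of its domain. We set $\langle x\rangle:=\sqrt{1+x^2}$.

\subsection{Comparison and order}

In this subsection we only use (A), (H2) and $0\le H\le\beta(|p|)$.

\begin{lemma}\label{lem:local}
Let $O\subset(s,T)\times\R$ be open and bounded. Let $u$ be a subsolution and $v$ a supersolution in $O$, semicontinuous on $\ol O$, one of which is locally Lipschitz in $x$ in $O$. If $u\le v$ on $\partial O\cap\{t<T\}$, then $u\le v$ in $O$.
\end{lemma}

\begin{proof}
This is standard. Otherwise, for small $\eta>0$, the function $u-v-\eta/(T-t)$ has a positive maximum, attained only in $O$. Double the space variable with the penalty $|x-y|^2/(2\delta)$ and apply \cite[Theorem 8.3]{CIL}. At the maximum points, $p_\delta:=(x_\delta-y_\delta)/\delta$ stays bounded by the Lipschitz assumption, and
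\[
\eta(T-s)^{-2}\le3\kappa^2\delta p_\delta^2+|H(t_\delta,x_\delta,p_\delta)-H(t_\delta,y_\delta,p_\delta)|.
\]
The right-hand side tends to $0$ with $\delta$, which is absurd.
\end{proof}

\begin{lemma}\label{lem:barrier}
Let $\phi\in C^2(\R)$ satisfy $|\phi'|\le K$ and $|\phi''|\le K'$. A subsolution with $u(s,\cdot)\le\phi$ satisfies $u\le\phi+(K'+\beta(K))(t-s)$ for $t\ge s$. A supersolution with $u(s,\cdot)\ge\phi$ satisfies $u\ge\phi-K'(t-s)$ for $t\ge s$.
\end{lemma}

\begin{proof}
Fix a bounded time interval, and let $m$ be larger than the linear growth rate of $|u|+|\phi|$ on it. Put $\zeta(r):=\log(1+e^r)$, so that $0<\zeta''<\zeta'<1$, and
\[
\psi(t,x):=m\sum_\pm\zeta\big(\pm x+c(t-s)-R\big),\qquad c:=1+\beta'(K+m).
\]
Then $|\partial_x\psi|\le m$ and $\partial_t\psi\ge|\partial^2_{xx}\psi|+\beta'(K+m)|\partial_x\psi|$. Hence $\phi+(K'+\beta(K))(t-s)+\psi$ is a classical supersolution, and $\phi-K'(t-s)-\psi$ is a classical subsolution. Since $\psi\ge m(|x|-R)$, Lemma \ref{lem:local} applies on large rectangles. Now let $R\to+\infty$.
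\end{proof}

We record three consequences for a solution $u$ and $t\ge s$. First, if $|u(s,y)-u(s,x)|\le\rho+K|y-x|$ for some $x$ and all $y$, then
\begin{equation}\label{eq:B1}
|u(t,y)-u(s,x)|\le\rho+K|y-x|+2K\sqrt{t-s}+\beta(K)(t-s).
\end{equation}
To see this, take $\phi(y)=u(s,x)\pm\big(\rho+K\sqrt{r^2+(y-x)^2}\big)$ and then $r=\sqrt{t-s}$. Second, if $\delta\le1$ and $|u(s,y)-\theta y|\le\rho+\delta|y|$ for all $y$, then
\begin{equation}\label{eq:B2}
|u(t,y)-\theta y|\le\rho+1+\delta|y|+C_\theta(t-s),\qquad C_\theta:=1+\beta(|\theta|+1).
\end{equation}
Third, if $u(s,y)/y$ has limits as $y\to\pm\infty$, which we call \emph{asymptotic slopes}, then $u(t,y)/y$ has the same limits, locally uniformly in $t$. Indeed, $u(s,\cdot)$ lies between $\phi\pm(C_\delta+\delta\langle y\rangle)$ for every $\delta>0$, where $\phi$ is a smooth function that is affine near $\pm\infty$.

\begin{lemma}\label{lem:global}
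Let $v$ be a Lipschitz solution with $v(s,\cdot)=g$. Every subsolution with $u(s,\cdot)\le g$ satisfies $u\le v$, and every supersolution with $u(s,\cdot)\ge g$ satisfies $u\ge v$.
\end{lemma}

\begin{proof}
Let $u$ be a subsolution. By Lemma \ref{lem:barrier}, applied with a mollification of $g$, the difference $u-v$ is bounded above on a given strip. By (H2), $v+\eta\langle x\rangle+\varpi(\eta)(t-s)$ is a supersolution there, for some $\varpi(\eta)$ tending to $0$ with $\eta$. Apply Lemma \ref{lem:local} and let $\eta\to0^+$. The other case is symmetric.
\end{proof}

Under (L), and by stationarity, every Lipschitz datum at any time $s$ thus generates a unique solution on $[s,+\infty)\times\R$, which is Lipschitz. By uniform approximation, existence and uniqueness extend to uniformly continuous data.

The next lemma is specific to dimension one.

\begin{lemma}\label{lem:order}
Let $u,v$ be regular solutions on $[s,+\infty)\times\R$ with $u(s,\cdot)\preceq v(s,\cdot)$. Suppose that these data have asymptotic slopes, and that those of $v$ are strictly larger than those of $u$ both at $+\infty$ and at $-\infty$. Then $u\preceq v$ at all times.
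\end{lemma}

\begin{proof}
The function $w:=v-u$ tends to $\pm\infty$ as $x\to\pm\infty$, locally uniformly in time. Suppose that $w(T,x_1)>c>w(T,x_2)$ with $x_1<x_2$. Let $O_1$ be the connected component of $\{w>c\}$ in $[s,T]\times\R$ that contains $(T,x_1)$. If $O_1$ is unbounded, it contains $[s,T]\times[R,+\infty)$ for large $R$. If it is bounded, it meets $\{t=s\}$, for otherwise Lemma \ref{lem:local} would give $w\le c$ in $O_1\cap\{t<T\}$. In both cases, a path in $\{w>c\}$ joins $(T,x_1)$ to a point $(s,y_1)$. Likewise, a path in $\{w<c\}$ joins $(T,x_2)$ to a point $(s,y_2)$. Since $w(s,\cdot)$ is nondecreasing, $y_2<y_1$. Two paths in the strip with endpoints in these positions must intersect, a contradiction.
\end{proof}

\begin{lemma}\label{lem:const}
If the difference of two regular solutions on $\R^2$ depends only on $t$, it is constant.
\end{lemma}

\begin{proof}
Let $v-u=c(t)$ and $s<T$. In $(s,T)\times(-1,1)$, the function $\tilde u:=u+\eta x^2+\varpi(\eta)(t-s)$ is a supersolution, for some $\varpi(\eta)$ tending to $0$ with $\eta$. By Lemma \ref{lem:local}, the maximum of $v-\tilde u$ on the closed rectangle is attained on its bottom or on its lateral sides. All maximum points have $x=0$, so the first case occurs. Hence $c(T)\le c(s)+\varpi(\eta)(T-s)$. Let $\eta\to0^+$, and then exchange $u$ and $v$.
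\end{proof}

\subsection{Gradient estimates}

We will work with smooth approximations. For $N>0$, let $\alpha_N$ agree with $\alpha$ on $[0,N]$ and be affine with slope $\alpha'(N)$ beyond $N$. Let $\pi_N$ be the projection of $\R$ onto $[-N,N]$, and set
\[
H^N(z,p):=H(z,\pi_Np)+\alpha'(N)(|p|-N)^+ .
\]
With even mollifiers $\rho_n$ supported in the ball of radius $1/n$, put
\[
H_n:=H^N*\rho_n,\qquad a_n:=\tfrac1n+\big(1-\tfrac1n\big)(\sqrt a*\rho_n)^2 .
\]
By Jensen's inequality, and after enlarging $\beta$ once and for all, both $H^N$ and $H_n$ lie between $\alpha_N(|p|)$ and $\beta(|p|)$. Moreover $|\partial_xa_n|\le2\kappa\sqrt{a_n}$.

Given a Lipschitz $g$, let $u_n$ solve the equation with coefficients $(a_n,H_n)$ and datum $g*\rho_n$ at time $0$. This equation is uniformly parabolic, and all derivatives of its coefficients are bounded. Hence $u_n$ exists and is smooth, and all its derivatives of positive order are bounded on strips \cite{LSU}. We write $v_n^\theta$ for $u_n$ when $g(x)=\theta x$. The space derivative $f$ of the difference of two such solutions satisfies a linear equation $\partial_tf=\partial_x(a_n\partial_xf+Bf)$, with $B$ and $\partial_xB$ bounded. By the maximum principle, the order $\preceq$ is preserved.

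If (L) holds, $g$ is $K$--Lipschitz and $N\ge L(K,T)$, then the Lipschitz solution $u$ with datum $g$ also solves the equation with coefficients $(a,H^N)$ up to time $T$. Applying \eqref{eq:B1} and then Lemma \ref{lem:global} to the half-relaxed limits of $u_n$, we get $u_n\to u$ locally uniformly on $[0,T)\times\R$.

\begin{prop}\label{prop:est}
Every Lipschitz solution $u$ on $[s,+\infty)\times\R$ satisfies the following estimates.
\begin{itemize}
\item[(i)] For $R\ge1$, $\chi(x):=e^{-|x|/R}$ and $t>s$, with $C_0$ depending only on $\alpha$ and $\kappa$,
\[
\int_s^t\!\!\int_\R\chi\,\alpha(|\partial_xu|)\le2\int_\R\chi\,\big(u(t,\cdot)-u(s,\cdot)\big)+C_0R\,(t-s).
\]
\item[(ii)] Let $m,T\ge1$. If $|u(s,y)-u(s,x_0)|\le m(1+|y-x_0|)$ for all $y$, then $u$ is $\Lambda(m,T)$--Lipschitz in $x$ on $[s+1/T,s+T]\times[x_0-T,x_0+T]$. The constant $\Lambda(m,T)$ does not depend on $u,s,x_0$ or $\omega$.
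\end{itemize}
\end{prop}

\begin{proof}
We may assume $s=0$, and we put $g:=u(0,\cdot)$.

(i) For large $N$ we have $(2\kappa+1)r\le\alpha_N(r)/2+C$ for all $r\ge0$, with $C$ independent of $N$. Since $|\partial_x(a_n\chi)|\le(2\kappa+1)\chi$, an integration by parts gives
\[
\frac d{dt}\int\chi u_n\ge\int\chi\Big(\frac12\alpha_N(|\partial_xu_n|)-C\Big).
\]
Integrate in time and let $n\to+\infty$, using the lower semicontinuity of convex functionals of the gradient. Finally, $\alpha_N(|\partial_xu|)=\alpha(|\partial_xu|)$ when $N$ is large.

(ii) Let $x_0=0$ and $g(0)=0$, so that $|g*\rho_n(y)|\le m(2+|y|)$. Below, $C$ denotes constants that depend only on $m,T,\beta$. Put $k:=m+1$, and let $K>k$ and $N\ge K$. By Lemma \ref{lem:barrier}, for $0\le t\le T+1$,
\begin{equation}\label{eq:rough}
|u_n(t,x)|\le C+m|x|,\qquad|v_n^k(t,x)-kx|\le C .
\end{equation}
Also $\alpha(K)t\le v_n^K(t,x)-Kx\le\beta(K)t$, by comparison with affine functions. We claim that, if $K$ is large in terms of $m,T,\alpha,\beta$ only, then $w:=u_n-v_n^K$ satisfies $\partial_xw\le0$ on $[1/T,T]\times[-T,T]$. Taking $N$ large and letting $n\to+\infty$, the claim gives $\partial_xu\le L(K,T+1)$ there. The lower bound follows by the reflection $x\mapsto-x$.

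Suppose that the claim fails. By Sard's theorem, there is a point $(t_1,x_1)$ with $1/T\le t_1\le T$ and $|x_1|\le T+1$ at which $\partial_xw>0$ and $c:=w(t_1,x_1)$ is a regular value of $w$ in $\{t>0\}$. Let $(t_*,t_1]$, with $t_*\ge0$, be the largest interval carrying a continuous curve $x=\Gamma(t)$ through $(t_1,x_1)$ along which $w=c$ and $\partial_xw>0$. This curve is bounded, because $K>m$.

We show that $t_*=0$. Otherwise, let $(t_*,y)$ be a limit point of the curve. By maximality and the implicit function theorem, $\partial_xw(t_*,y)=0$. Subtracting the two equations, we find $\partial_tw=a_n\partial^2_{xx}w$ at this point, and $\partial_tw\ne0$ because $c$ is a regular value. Near $(t_*,y)$, the set $\{w=c\}$ is therefore a graph $t=h(x)$ with $h'(y)=0$ and $h''(y)=-1/a_n<0$. So it lies in $\{t\le t_*\}$, which is impossible.

Let $y_0:=\liminf_{t\to0^+}\Gamma(t)$. Since $w(0,y_0)=c=w(t_1,x_1)$, we have
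\[
-2m-m|y_0|-Ky_0\le c\le C+K(T+1)-\alpha(K)/T .
\]
As $K>m$, it follows that
\begin{equation}\label{eq:far}
\max\{y_0,0\}\ge\frac{\alpha(K)}{2TK}-C .
\end{equation}
In particular $y_0>0$ if $K$ is large.

Now let $D$ be the closure of $\{0<t\le t_1,\ x\ge\Gamma(t)\}$, and let $\eta>0$. By \eqref{eq:rough}, the function $u_n-v_n^k-\eta t$ attains its maximum on $D$. The equation excludes maximum points with $t>0$ and $x>\Gamma(t)$. Points with $t>0$ and $x=\Gamma(t)$ are excluded too, since $v_n^k\preceq v_n^K$ gives $\partial_x(u_n-v_n^k)\ge\partial_xw>0$ there. So the maximum is attained at $t=0$. Letting $\eta\to0^+$ and using \eqref{eq:rough}, we get
\[
-C\le(u_n-v_n^k)(t_1,x_1)\le\sup_{y\ge y_0}\big(g*\rho_n(y)-ky\big)\le2m-y_0 .
\]
Thus $y_0\le C$. For large $K$ this contradicts \eqref{eq:far}, because $\alpha$ is superlinear.
\end{proof}

\begin{prop}\label{prop:exist}
Let $g$ be continuous with $|g(x)|\le C+m_0|x|$. There is a regular solution $u$ on $[s,+\infty)\times\R$ with $u(s,\cdot)=g$ which satisfies Proposition \ref{prop:est}(i). It also satisfies Proposition \ref{prop:est}(ii), from any initial time $s'\ge s$, for all $m\ge\max\{m_0,1\}$ and with $\Lambda(m+1,T)$ in place of $\Lambda(m,T)$.
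\end{prop}

\begin{proof}
Take Lipschitz functions $g_j\to g$ locally uniformly, with $|g_j|\le C+1+m_0|x|$, and let $u^j$ be the corresponding Lipschitz solutions. By Lemma \ref{lem:barrier}, $|u^j|\le C'+m_0|x|$ on each strip. By Proposition \ref{prop:est}(ii) and \eqref{eq:B1}, they are locally equicontinuous on $[s,+\infty)\times\R$. Any limit $u$ is a regular solution, and (i) passes to the limit by lower semicontinuity. If $u(s',\cdot)$ satisfies the hypothesis of (ii) with $m\ge m_0$, then $u^j(s',\cdot)$ satisfies it with $m+1$ for large $j$. This follows from the growth bound for large $|y|$, and from the convergence for the other $y$.
\end{proof}

We do not claim that this solution is unique, and we will not need it. We end the section by checking (L).

\begin{proof}[Proof of Proposition \ref{prop:L}]
If $g$ is $K$--Lipschitz, then $v_n^{-K}\preceq u_n\preceq v_n^K$. So it suffices to bound $f:=\partial_xv$, for $v=v_n^{\pm K}$ and $t\le T$, by a constant $L$ independent of $n$ and of large $N$. Indeed, for $N\ge L$, estimate \eqref{eq:B1} and stability then produce a solution of \eqref{eq:HJ} as a limit point of $(u_n)$. With $\mathcal L:=\partial_t-a_n\partial^2_{xx}-\partial_pH_n\,\partial_x$, we have
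\[
\mathcal Lf=\partial_xa_n\,\partial_xf+\partial_xH_n,\qquad\mathcal L(\partial_tv)=\partial_ta_n\,\partial_xf+\partial_tH_n .
\]
In case (a), $|\partial_xH_n|\le\kappa(2+|f|)$, and the maximum principle gives $2+|f|\le(2+K)e^{\kappa t}$.

For the other cases, note that at each fixed time there are points $x_j$ at which $|f|\to\sup|f|$ and $\partial_xf\to0$. At these points,
\begin{equation}\label{eq:extr}
H_n(t,x_j,f)=\partial_tv+o(1).
\end{equation}
In case (c), take $N\ge L$. The maximum principle gives $\partial_tv\le\sup_{|p|\le K+1}H$, while $H_n\ge\inf_{|p|\ge L-1}H$ for $|p|\ge L$. Hence $|f|\le L$ by \eqref{eq:extr}.

In case (b), let $Z(t):=1+\sup_{[0,t]\times\R}|\partial_tv|$. Fix $t_0$ and $\tau>0$, and put $Z:=Z(t_0+\tau)$ and $F:=1+\sup_{[0,t_0+\tau]\times\R}|f|$. Since $\alpha_N(r)\ge2r-C$ for large $N$, \eqref{eq:extr} yields $F\le Z/2+C$. Let $q:=\sqrt{a_n}\,|\partial_xf|$. The equation gives $1+H_n\le Z+q$. The inequalities in (b) are inherited by the approximations, so $|\mathcal Lf|+|\mathcal L(\partial_tv)|\le C(q+Z)$. Therefore
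\[
\mathcal L\Big(\pm\partial_tv+\frac{f^2}{2F}\Big)\le C(q+Z)-\frac{q^2}F\le C'Z .
\]
By the maximum principle, $Z\le Z(t_0)+F/2+C'\tau Z$. For $\tau=1/(4C')$ we obtain $Z(t_0+\tau)\le2Z(t_0)+C$. Since $Z(0)\le1+\beta(K)$, iterating bounds $Z(T)$, and hence $f$.
\end{proof}

\section{About stationary solutions}\label{sec:stat}

\subsection{Chains and their slopes}

Let $\Env$ be the closure in $C(\R^2)\times C(\R^3)$ of the set of all realizations of $e=(a,H)$, and let $P$ be the law of $e$. Every element of $\Env$ satisfies our assumptions; for (L), this follows from \eqref{eq:B1} and stability. The measure $P$ is invariant and ergodic under translations, and it suffices to prove Theorem \ref{thm:main} for $P$--almost every $e$. Translations also act continuously on the Polish space $\X:=\{u\in C(\R^2):u(0)=0\}$, by $\tau_zu:=u(z+\cdot)-u(z)$.

\begin{definition}
A \emph{chain} of length $k\ge0$ is a translation invariant probability measure on $\Env\times\X^k$, with first marginal $P$, under which the components $u_1,\dots,u_k$ are almost surely regular solutions on $\R^2$ in the environment $e$, and
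\[
u_1\preceq\dots\preceq u_k,\qquad\E\int_0^1|\partial_xu_i(0,x)|\,dx<+\infty .
\]
A chain \emph{extends} another one if the latter is obtained from it by forgetting some components.
\end{definition}

We often denote a chain by the list of its components. By the ergodic decomposition theorem \cite{Va}, every chain is a mixture of ergodic chains. If it extends an ergodic chain $\mu$, then so do almost all the chains in this mixture, because $\mu$ is extremal among invariant measures.

Increments in time are not obviously integrable. To deal with this we set, for a given $b>0$,
\[
u^\sharp(t,x):=\sup_y\big(u(t,y)-b\langle y-x\rangle\big),\qquad u_\flat(t,x):=\inf_y\big(u(t,y)+b\langle y-x\rangle\big),
\]
and $J^\sharp(u):=u^\sharp(1,0)-u^\sharp(0,0)$, $J_\flat(u):=u_\flat(1,0)-u_\flat(0,0)$. If $u$ is a solution and $u^\sharp(0,0)$, $u_\flat(0,0)$ are finite, Lemma \ref{lem:barrier} gives
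\begin{equation}\label{eq:J}
J^\sharp(u)\le b+\beta(b),\qquad J_\flat(u)\ge-b .
\end{equation}

\begin{lemma}\label{lem:slopes}
Let $u$ be a component of a chain.
\begin{itemize}
\item[(i)] Almost surely, $u(0,x)/x$ has a limit $\Theta$ as $|x|\to+\infty$. Its mean is $\theta(u):=\E\,u(0,1)$.
\item[(ii)] If $|\Theta|<b$ almost surely, then $u(n,0)/n$ converges almost surely to a limit in $[-b,b+\beta(b)]$. The mean $\lambda(u)$ of this limit equals both $\E J^\sharp(u)$ and $\E J_\flat(u)$.
\item[(iii)] If the chain is ergodic, then almost surely
\begin{equation}\label{eq:shape}
u(t,x)=\lambda(u)t+\theta(u)x+o(t+|x|)\qquad\text{as }t+|x|\to+\infty,\ t\ge0 .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) is Birkhoff's theorem for $\partial_xu(0,\cdot)$.

For (ii), Birkhoff's theorem and \eqref{eq:J} show that $u^\sharp(n,0)/n$ and $u_\flat(n,0)/n$ converge almost surely. The limits lie in $[-\infty,b+\beta(b)]$ and $[-b,+\infty]$, and have means $\E J^\sharp$ and $\E J_\flat$, respectively. The finite variable $(u^\sharp-u_\flat)(n,0)$ has a law independent of $n$, so the two limits coincide. We conclude because $u_\flat-b\le u\le u^\sharp+b$.

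For (iii), note that $\Theta$ is translation invariant, since asymptotic slopes are preserved. Hence it equals $\theta:=\theta(u)$, and (ii) applies. For fixed $z$, the law of $u(z+(n,0))-u(n,0)$ does not depend on $n$. So the limit in (ii) is invariant too, and equals $\lambda:=\lambda(u)$. Given $\delta\in(0,1)$, the variables
\[
Y_n:=\sup_x\big(|u(n,x)-u(n,0)-\theta x|-\delta|x|\big)
\]
are finite and form a stationary sequence. By Birkhoff's theorem, almost surely there is $m\ge Y_0$ such that the times $0=n_0<n_1<\dots$ at which $Y_n\le m$ have positive density. In particular $n_{j+1}/n_j\to1$. For $n_j\le t\le n_{j+1}$, estimate \eqref{eq:B2} gives
\[
|u(t,x)-u(n_j,0)-\theta x|\le m+1+\delta|x|+C_\theta(t-n_j).
\]
Since $u(n_j,0)/n_j\to\lambda$ and $\delta$ is arbitrary, \eqref{eq:shape} follows.
\end{proof}

\subsection{Existence of ordered pairs}

For $\xi\in\Env\times\X^k$ and a rectangle $Q$ with sides parallel to the axes, define the empirical measure
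\[
\mathsf m_Q[\xi]:=\frac1{|Q|}\int_Q\delta_{\tau_z\xi}\,dz .
\]
In forming it, a function defined only for $t\ge s$ is extended to $t<s$ by its values at time $s$, and is taken modulo constants. If both sides of $Q_n$ tend to infinity, every weak limit of $\mathsf m_{Q_n}[\xi_n]$ is translation invariant.

Let $\mu$ be an ergodic chain, and let a countable family of $\mu$--integrable Borel functions be given. A point $\xi$ is \emph{typical} if its components are ordered regular solutions satisfying \eqref{eq:shape}, and if, for every rectangle $Q$ with rational vertices, $\mathsf m_{Q/\eps}[\xi]\to\mu$ as $\eps\to0^+$, both weakly and against each function of the family. Almost every point is typical. This follows from the multiparameter ergodic theorem \cite[Chapter 6]{Kr} for rectangles with a vertex at the origin, and by inclusion-exclusion for the others.

For $N,m\in\N$, let $\K_{N,m}$ be the closed set of all $v\in\X$ such that, for $|t|\le N$, the function $v(t,\cdot)$ is $m$--Lipschitz on $[-N,N]$ and $|v(t,y)-v(t,0)|\le m(1+|y|)$ for all $y$.

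\begin{lemma}\label{lem:tight}
Let $\nu_n$ be probability measures on $\Env\times\X$ with tight first marginals. Suppose that, for every $N$, the component $v$ is $\nu_n$--almost surely a solution on $[-N,+\infty)\times\R$ when $n$ is large, and that $\lim_m\limsup_n\nu_n(v\notin\K_{N,m})=0$. Then $(\nu_n)$ is tight. Under any of its limits, $v$ is almost surely a regular solution on $\R^2$.
\end{lemma}

\begin{proof}
Let $v\in\K_{N,m}$, $|t|\le N$ and $|x|\le N-1$. Then $|v(t,y)-v(t,x)|\le K|y-x|$ for all $y$, with $K$ depending only on $N$ and $m$. If $v$ is a solution, \eqref{eq:B1} gives it a modulus of continuity on $[-N+1,N-1]^2$ that depends only on $N$ and $m$. This proves tightness. The last assertion follows from the portmanteau theorem, since the sets $\K_{N,m}$ are closed and viscosity solutions are stable.
\end{proof}

\begin{prop}\label{prop:pair}
For every $\theta\in\R$ there is an ergodic chain $(u_-,u_+)$ with $\theta(u_-)<\theta<\theta(u_+)$.
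\end{prop}

\begin{proof}
Let $\mu$ be either $P$ or an ergodic chain $(u)$ of length one. Let $\theta'\in\R$, with $\theta'>\theta(u)$ in the second case. We claim that $\mu$ can be extended to a chain by a last component $v$ with $|\theta(v)-\theta'|\le1$. This suffices. Indeed, apply the claim to $P$ with $\theta'=\theta-2$, and select an ergodic component $(u_-)$ with $\theta(u_-)\le\theta-1$. Then apply it to $(u_-)$ with $\theta'=\theta+2$, and select an ergodic component with $\theta(u_+)\ge\theta+1$.

To prove the claim, fix a point $\xi$ typical for $\mu$. Let $g(x):=\theta'x$ in the first case, and $g(x):=u(0,x)+(\theta'-\theta(u))x$ in the second. Let $v$ be a solution with $v(0,\cdot)=g$ given by Proposition \ref{prop:exist}. In the second case, $u\preceq v$ by Lemma \ref{lem:order}. By \eqref{eq:B2}, for every $\delta\in(0,1]$ there is $\rho_\delta$ such that
\begin{equation}\label{eq:vlin}
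|v(t,x)-\theta'x|\le\rho_\delta+\delta|x|+C_{\theta'}t\qquad(t\ge0).
\end{equation}
Fix an integer $j\ge4C_{\theta'}$. For $R\ge1$, put $Q_R:=[R,2R]\times[0,jR]$ and $\nu_R:=\mathsf m_{Q_R}[(\xi,v)]$. In what follows, constants do not depend on $R$. By \eqref{eq:vlin} and the estimate of Proposition \ref{prop:est}(i),
\begin{equation}\label{eq:energy}
\int_0^{2R}\!\!\int_{-R}^{(j+1)R}\alpha(|\partial_xv|)\,dx\,dt\le CR^2 .
\end{equation}

For $(t,x)\in[0,2R]\times[0,jR]$, let
\[
M(t,x):=\sup_y\frac{|v(t,y)-v(t,x)|}{1+|y-x|}.
\]
By \eqref{eq:vlin}, the points with $|y-x|\ge R$ contribute at most $C$. The others contribute at most the uncentered Hardy-Littlewood maximal function of the restriction of $\partial_xv(t,\cdot)$ to $[-R,(j+1)R]$. The weak $L^1$ inequality and \eqref{eq:energy} give $|\{M>m\}|\le CR^2/m$ for large $m$. Suppose now that $R\ge N+1$, $(t,x)\in Q_R$ and $M(t-N-1,x)\le m$, with $m$ large. Then \eqref{eq:B1} and the interior estimate in Proposition \ref{prop:exist} show that $\tau_{(t,x)}v\in\K_{N,m'}$, with $m'$ depending only on $N$ and $m$. So Lemma \ref{lem:tight} applies, and $\nu_R$ converges along a sequence $R\to+\infty$ to an invariant measure $\nu$ extending $\mu$. The order relation passes to the limit.

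By \eqref{eq:energy}, the $\nu_R$--mean of $\int_0^1\alpha(|\partial_xv(0,x)|)\,dx$ is bounded. By lower semicontinuity its $\nu$--mean is finite, so $\nu$ is a chain. By Jensen's inequality and the superlinearity of $\alpha$, the variable $v(0,1)$ is uniformly integrable under the measures $\nu_R$. Hence, along the sequence,
\[
\theta(v)=\lim_R\frac1{|Q_R|}\int_{Q_R}\big(v(t,x+1)-v(t,x)\big)\,dx\,dt .
\]
The integral in $x$ telescopes, and \eqref{eq:vlin} gives $|\theta(v)-\theta'|\le\delta+4C_{\theta'}/j$ for every $\delta>0$. This proves the claim.
\end{proof}

\subsection{Trapped solutions}\label{sec:trap}

Fix an ergodic chain $\mu_0=(u_-,u_+)$, and put $\theta_\pm:=\theta(u_\pm)$ and $b:=\max|\theta_\pm|+2$. We say that a chain is \emph{over} $\mu_0$ if $e$ and its first and last components have joint law $\mu_0$. Lemma \ref{lem:slopes}(ii) applies, with this $b$, to all the components of such a chain. A solution $v$ is \emph{trapped} if $u_-\preceq v\preceq u_+$ on its domain. In that case
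\begin{equation}\label{eq:dom}
|v(t,y)-v(t,x)|\le\max_\pm|u_\pm(t,y)-u_\pm(t,x)| .
\end{equation}
Let $W_N$ be the least $m\ge0$ such that, for $|t|\le N$, both $u_\pm(t,\cdot)$ are $m$--Lipschitz on $[-N,N]$ and satisfy $|u_\pm(t,y)-u_\pm(t,0)|\le m+(b-1)|y|$ for all $y$. This is a Borel function. It is almost surely finite, by regularity and by \eqref{eq:B2} applied from time $-N$. From now on, the countable family in the definition of typical points consists of
\begin{equation}\label{eq:family}
\mathbf 1_{\{W_N>m\}}\quad\text{and}\quad(|u_\pm(0,1)|-m)^+,\qquad N,m\in\N .
\end{equation}

\begin{lemma}\label{lem:closure}
Let $\mu$ be a chain of length $k$ over $\mu_0$. Let $\nu_n$ be probability measures on $(\Env\times\X^k)\times\X^l$ whose first marginals converge to $\mu$, weakly and against the functions \eqref{eq:family}. Suppose that, for every $N$ and all large $n$, the last $l$ components are $\nu_n$--almost surely trapped solutions on $[-N,+\infty)\times\R$, and $W_1$ is $\nu_n$--almost surely finite. Then a subsequence converges weakly to a measure $\nu$ under which these components are trapped regular solutions on $\R^2$. Along the subsequence, each such component $v$ satisfies $\int v(0,1)\,d\nu_n\to\int v(0,1)\,d\nu$ and
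\[
\limsup_n\int J^\sharp(v)\,d\nu_n\le\int J^\sharp(v)\,d\nu,\qquad\liminf_n\int J_\flat(v)\,d\nu_n\ge\int J_\flat(v)\,d\nu .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dom}, $W_N\le m$ implies $v\in\K_{N,m}$ when $m\ge b$. So Lemma \ref{lem:tight} applies. Again by \eqref{eq:dom}, the variable $v(0,1)$ is uniformly integrable. On $\{W_1\le m\}$, the suprema defining $v^\sharp(0,0)$ and $v^\sharp(1,0)$ can be restricted to $|y|\le m+b$. Thus $J^\sharp(v)$ agrees with a continuous function of $v$ outside an event whose probability is small, under $\nu$ and under $\nu_n$ for large $n$. It follows that $J^\sharp(v)$ converges in law, and the same holds for $J_\flat(v)$. The two inequalities now follow from \eqref{eq:J} and Fatou's lemma.
\end{proof}

\begin{lemma}\label{lem:cont}
For every $\eta>0$ there is $C_\eta\ge1$ such that every chain $(u_-,v,w,u_+)$ over $\mu_0$ satisfies
\[
|\lambda(w)-\lambda(v)|\le\eta+C_\eta\big(\theta(w)-\theta(v)\big).
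\]
\end{lemma}

\begin{proof}
Otherwise, since $\lambda$ is bounded, there are chains $\nu_n$ over $\mu_0$ with $|\lambda(w)-\lambda(v)|\ge\eta$ and $\theta(w)-\theta(v)\to0$. By Lemma \ref{lem:closure}, a subsequence converges to a chain $\nu$, and the values of $\theta$ converge. The values of $\lambda$ converge too, because $\lambda=\E J^\sharp=\E J_\flat$ is both upper and lower semicontinuous along the subsequence. Under $\nu$, the nonnegative variable $(w-v)(0,1)$ has mean zero. By stationarity and continuity, $w-v$ almost surely depends only on $t$. Lemma \ref{lem:const} gives $w=v$, which contradicts $|\lambda(w)-\lambda(v)|\ge\eta$.
\end{proof}

The next result links the scaling limits of trapped solutions to chains.

\begin{prop}\label{prop:LE}
Let $\mu$ be an ergodic chain over $\mu_0$, let $\xi$ be typical for $\mu$, and let $s\ge0$ and $\eps_n\to0^+$. Let $v_1^n,\dots,v_l^n$ be trapped solutions on $[s/\eps_n,+\infty)\times\R$, with $\eps_nv_i^n(s/\eps_n,0)$ bounded.
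\begin{itemize}
\item[(i)] Along a subsequence, $\eps_nv_i^n(\cdot/\eps_n)$ converges locally uniformly on $[s,+\infty)\times\R$ to a Lipschitz function $\bar v_i$, for each $i$.
\item[(ii)] For every closed rectangle $Q\subset(s,+\infty)\times\R$ with rational vertices, there is an invariant measure extending $\mu$ by trapped regular solutions $v_1,\dots,v_l$ on $\R^2$ such that
\[
\frac1{|Q|}\int_Q\partial_x\bar v_i=\theta(v_i),\qquad\frac1{|Q|}\int_Q\partial_t\bar v_i=\lambda(v_i).
\]
Every relation $\preceq$ that holds for all $n$ among the $v_i^n$ and the components of $\xi$ holds almost surely under this measure.
\end{itemize}
\end{prop}

\begin{proof}
We drop the index $i$ and put $V_n:=\eps_nv^n(\cdot/\eps_n)$. By \eqref{eq:shape}, on bounded time intervals,
\begin{equation}\label{eq:shapeeps}
|\eps u_\pm(t/\eps,y/\eps)-\lambda(u_\pm)t-\theta_\pm y|\le o(1)(1+|y|)\qquad\text{as }\eps\to0^+ .
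\end{equation}
Together with \eqref{eq:dom}, this gives
\begin{equation}\label{eq:macroLip}
|V_n(t,y)-V_n(t,x)|\le o(1)+(b-1)|y-x|\qquad\text{for all }y\in\R,
\end{equation}
uniformly for $(t,x)$ in compact sets. By \eqref{eq:B1}, also $|V_n(t',x)-V_n(t,x)|\le o(1)+\beta(b)|t'-t|$ on compact sets. Item (i) follows from the Arzel\`a-Ascoli theorem.

Apply Lemma \ref{lem:closure} to $\nu_n:=\mathsf m_{Q/\eps_n}[(\xi,v_1^n,\dots,v_l^n)]$. The limit $\nu$ is invariant and inherits the order relations. By \eqref{eq:dom}, $(u_-,v,u_+)$ is a chain under $\nu$. By \eqref{eq:macroLip}, the functions $V_n^\sharp:=\eps_n(v^n)^\sharp(\cdot/\eps_n)$ also converge locally uniformly to $\bar v$. Hence
\[
\int J^\sharp(v)\,d\nu_n=\frac1{|Q|}\int_Q\frac{V_n^\sharp(t+\eps_n,x)-V_n^\sharp(t,x)}{\eps_n}\,dt\,dx\longrightarrow\frac1{|Q|}\int_Q\partial_t\bar v,
\]
since the integral in $t$ telescopes. The same limit is obtained for $J_\flat$. By Lemma \ref{lem:closure}, this limit lies between $\int J_\flat(v)\,d\nu$ and $\int J^\sharp(v)\,d\nu$, and both equal $\lambda(v)$. The identity for $\partial_x\bar v$ is obtained in the same way from $v(0,1)$.
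\end{proof}

\section{The homogenization result}\label{sec:hom}

Fix $\theta\in\R$ and $\eta>0$. Let $\mu_0$ be given by Proposition \ref{prop:pair}, so that $\theta_-<\theta<\theta_+$, and let $C_\eta$ be given by Lemma \ref{lem:cont}. We first select an almost minimal pair around $\theta$.

\begin{prop}\label{prop:gap}
There are an ergodic chain $\mu=(u_-,u_1,u_2,u_+)$ over $\mu_0$, with $\theta(u_1)\le\theta\le\theta(u_2)$, and an affine function $\ell:\R\to\R$, such that every chain $(u_-,u_1,v,u_2,u_+)$ extending $\mu$ satisfies
\[
|\lambda(v)-\ell(\theta(v))|\le4\eta .
\]
\end{prop}

\begin{proof}
Write $\theta_i:=\theta(u_i)$ and $\lambda_i:=\lambda(u_i)$. Let $d$ be the infimum of $\theta_2-\theta_1$ over all ergodic chains $(u_-,u_1,u_2,u_+)$ over $\mu_0$ with $\theta_1\le\theta\le\theta_2$. This class is not empty, since it contains $(u_-,u_-,u_+,u_+)$. Choose $\mu$ in it with $\theta_2-\theta_1\le d+\eta/C_\eta$. By Lemma \ref{lem:cont}, there is $c\in[-C_\eta,C_\eta]$ such that $\ell(p):=\lambda_1+c(p-\theta_1)$ satisfies $|\lambda_2-\ell(\theta_2)|\le\eta$.

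Since $\ell$ is affine, the ergodic decomposition allows us to consider only ergodic extensions. If $\theta(v)\le\theta$, the chain $(u_-,v,u_2,u_+)$ belongs to the class above, so $\theta_2-\theta(v)\ge d$. Hence $|\theta(v)-\theta_i|\le\eta/C_\eta$ for $i=1$. If $\theta(v)>\theta$, the same holds for $i=2$. In both cases $|\lambda(v)-\lambda_i|\le2\eta$ by Lemma \ref{lem:cont}, and
\[
|\lambda(v)-\ell(\theta(v))|\le|\lambda(v)-\lambda_i|+|\lambda_i-\ell(\theta_i)|+|c|\,|\theta(v)-\theta_i|\le4\eta .\qedhere
\]
\end{proof}

For $s\ge0$, $y\in\R$ and $\delta>0$, let $U^\eps_\pm$ be the Lipschitz solutions of \eqref{eq:eps} on $[s,+\infty)\times\R$ with
\[
U^\eps_\pm(s,x)=\theta(x-y)\pm\delta|x-y| .
\]
We denote by $\limsup^*$ and $\liminf_*$ the half-relaxed limits as $\eps\to0^+$.

\begin{prop}\label{prop:cone}
For all $\theta\in\R$ and $\eta>0$ there are constants $\lambda\in\R$ and $\delta>0$ such that, almost surely, for all $t>s\ge0$ and $y\in\R$,
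\begin{equation}\label{eq:cone}
\textstyle\limsup^*U^\eps_+(t,y)\le(\lambda+8\eta)(t-s),\qquad\liminf_*U^\eps_-(t,y)\ge(\lambda-8\eta)(t-s).
\end{equation}
\end{prop}

\begin{proof}
Let $\mu$ and $\ell$ be given by Proposition \ref{prop:gap}, and let $c$ be the slope of $\ell$. Choose $\sigma\in(0,1/2)$ with $2\sigma(\theta_+-\theta_-)C_\eta\le\eta$, and put
\[
\lambda:=\ell(\theta),\qquad\delta:=\tfrac\sigma2\min\{\theta_+-\theta,\theta-\theta_-\}.
\]
The typical points of $\mu$ contain a $\sigma$--compact set of full measure, whose projection on $\Env$ is a Borel set of full $P$--measure. So it suffices to prove \eqref{eq:cone} in the environment $e$ of a typical point $\xi=(e,u_-,u_1,u_2,u_+)$. Fix $s$, $y$ and an arbitrary sequence $\eps=\eps_n\to0^+$, whose index we omit.

\emph{Step 1: four trapped solutions.} For $i\in\{-,1,2,+\}$, let $g_i(x):=u_i(s/\eps,x)-u_i(s/\eps,y/\eps)$. By \eqref{eq:shape}, $g_i$ has both asymptotic slopes equal to $\theta_i$, and
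\begin{equation}\label{eq:data}
|\eps g_i(x/\eps)-\theta_i(x-y)|\le o(1)(1+|x-y|).
\end{equation}
If $\theta=\theta_i$ for some $i\in\{1,2\}$, let $g:=g_i$ and $v:=u_i-u_i(s/\eps,y/\eps)$. Otherwise, let $g$ be the convex combination of $g_1$ and $g_2$ with asymptotic slope $\theta$, and let $v$ be a regular solution with datum $g$ at time $s/\eps$. In both cases $u_1\preceq v\preceq u_2$, using Lemma \ref{lem:order} in the second. Let $w^0,w^+,w^-$ be regular solutions with the following data at time $s/\eps$:
\begin{gather*}
h^0:=(1-2\sigma)g+2\sigma g_-,\\
h^+:=(1-\sigma)g+\sigma\max\{g_-,g_+\},\qquad h^-:=(1-\sigma)g+\sigma\min\{g_-,g_+\}.
\end{gather*}
They exist by Proposition \ref{prop:exist}. We have $g_-\preceq h^0\preceq g$ and $h^0\preceq h^\pm\preceq g_+$. In each of these relations, the asymptotic slopes are strictly ordered at both ends. By Lemma \ref{lem:order},
\[
u_-\preceq w^0\preceq v\preceq u_+,\qquad w^0\preceq w^\pm\preceq u_+ .
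\]

\emph{Step 2: their scaling limits.} By Proposition \ref{prop:LE}(i), along a subsequence these four solutions have Lipschitz scaling limits $\bar v,\bar w^0,\bar w^\pm$. Let $D$ be any of the three functions $\bar v-\bar w^0$ and $\bar w^\pm-\bar w^0$. We combine Proposition \ref{prop:LE}(ii) with Proposition \ref{prop:gap} and Lemma \ref{lem:cont}, and let $Q$ shrink to a Lebesgue point. This gives
\begin{equation}\label{eq:ae}
|\partial_t\bar v-\ell(\partial_x\bar v)|\le4\eta,\qquad|\partial_tD|\le\eta+C_\eta\,\partial_xD\qquad\text{a.e. in }(s,+\infty)\times\R .
\end{equation}
By \eqref{eq:data}, $\bar v(s,x)=\theta(x-y)$ and $|D(s,x)|\le2\sigma(\theta_+-\theta_-)|x-y|$.

The first inequality in \eqref{eq:ae} says that the derivative of $\bar v$ in the direction $(1,-c)$ is within $4\eta$ of $\ell(0)$. Integrating it along the segment from $(s,y+c(t-s))$ to $(t,y)$, we find
\[
|\bar v(t,y)-\lambda(t-s)|\le4\eta(t-s).
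\]
Integrating the second inequality in the directions $(1,\mp C_\eta)$, we find
\[
D(s,y-C_\eta(t-s))-\eta(t-s)\le D(t,y)\le D(s,y+C_\eta(t-s))+\eta(t-s).
\]
By the choice of $\sigma$, it follows that $|D(t,y)|\le2\eta(t-s)$. Altogether,
\begin{equation}\label{eq:wpm}
|\bar w^\pm(t,y)-\lambda(t-s)|\le8\eta(t-s).
\end{equation}

\emph{Step 3: comparison.} By \eqref{eq:data} and the choice of $\delta$, for all $x\in\R$,
\[
\eps h^+(x/\eps)\ge\theta(x-y)+2\delta|x-y|-o(1)(1+|x-y|)\ge U^\eps_+(s,x)-o(1).
\]
Lemma \ref{lem:global} gives $U^\eps_+\le\eps w^+(\cdot/\eps)+o(1)$, and similarly $U^\eps_-\ge\eps w^-(\cdot/\eps)-o(1)$. The convergence to $\bar w^\pm$ is locally uniform and the sequence $\eps_n$ was arbitrary, so \eqref{eq:wpm} implies \eqref{eq:cone}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The effective Hamiltonian.} Let $u^\eps_\theta$ be the solution with initial datum $\theta x$. Given $\theta$ and $\eta$, take $\lambda$ and $\delta$ from Proposition \ref{prop:cone}, and $s=y=0$. If $|\theta'-\theta|\le\delta$, then $U^\eps_-\le u^\eps_{\theta'}\le U^\eps_+$. So, almost surely, all limit points of $u^\eps_{\theta'}(1,0)$ lie within $8\eta$ of $\lambda$. Taking $\theta'=\theta$ and $\eta=1/n$, we see that $u^\eps_\theta(1,0)$ converges almost surely to a constant $\ol H(\theta)$. It then follows that $|\ol H(\theta')-\lambda|\le8\eta$ whenever $|\theta'-\theta|\le\delta$, so $\ol H$ is continuous. Comparison with $\theta x+\alpha(|\theta|)t$ and $\theta x+\beta(|\theta|)t$ gives the stated bounds, for any $\alpha,\beta$ as in (H1).

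For each $\eta=1/n$, cover $\R$ by countably many of the intervals $(\theta-\delta/2,\theta+\delta/2)$, and intersect all the corresponding events. If $|\theta'-\theta|<\delta/2$, the data $\theta'x\pm\frac\delta2|x|$ lie between the data $\theta x\pm\delta|x|$. We thus obtain a single event of probability 1 on which the following holds. For all $\theta\in\R$ and $\eta>0$ there is $\delta>0$ such that, for all $t>s\ge0$ and $y\in\R$,
\begin{equation}\label{eq:cone2}
\textstyle\limsup^*U^\eps_+(t,y)\le(\ol H(\theta)+\eta)(t-s),\qquad\liminf_*U^\eps_-(t,y)\ge(\ol H(\theta)-\eta)(t-s).
\end{equation}
We fix an environment in this event.

\emph{General initial data.} By comparison and uniform approximation, we may assume that $g$ is $K$--Lipschitz. By \eqref{eq:B1}, $|u^\eps(t,x)-g(x)|\le2K\sqrt{\eps t}+\beta(K)t$. Hence $\ol u:=\limsup^*u^\eps$ and $\ul u:=\liminf_*u^\eps$ have linear growth and equal $g$ at $t=0$.

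We show that $\ol u$ is a subsolution of \eqref{eq:eff}. Let $\phi\in C^1$ touch $\ol u$ from above at $z_0=(t_0,x_0)$, with $t_0>0$, and put $(\lambda,\theta):=(\partial_t\phi,\partial_x\phi)(z_0)$. Given $\eta>0$, take $\delta$ as in \eqref{eq:cone2}, and choose $j\ge1$ with
\[
\delta j\ge2|\lambda|+2\beta(|\theta|+\delta).
\]
For small $r>0$, let $s:=t_0-r$, $y:=x_0$ and $O:=(s,t_0+r)\times(x_0-jr,x_0+jr)$. On $\ol O$,
\[
\ol u(t,x)\le\phi(z_0)-\lambda r+\lambda(t-s)+\theta(x-x_0)+o(r).
\]
Lemma \ref{lem:barrier}, applied with affine functions, gives $U^\eps_+(t,x)\ge\theta(x-x_0)+\delta|x-x_0|$. By the choice of $j$, for all small $\eps$ we therefore have
\[
u^\eps\le U^\eps_++\phi(z_0)-\lambda r+o(r)
\]
on the bottom and on the lateral sides of $O$. By Lemma \ref{lem:local}, the same holds in $O$. Taking the upper half-relaxed limit at $z_0$ and using \eqref{eq:cone2}, we get
\[
\phi(z_0)=\ol u(z_0)\le(\ol H(\theta)+\eta)r+\phi(z_0)-\lambda r+o(r).
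\]
Letting $r\to0^+$ and then $\eta\to0^+$, we conclude that $\lambda\le\ol H(\theta)$.

The proof that $\ul u$ is a supersolution is symmetric, with the same $j$. It uses the bound $U^\eps_-(t,x)\le\theta(x-x_0)-\delta|x-x_0|+\beta(|\theta|+\delta)(t-s)$.

Since $\ol H$ is continuous, \eqref{eq:eff} has a Lipschitz solution $\bar u$. Lemma \ref{lem:global}, applied to the coefficients $(0,\ol H)$, shows that $\ol u$ lies below this solution and $\ul u$ above it. So the three functions coincide, and $u^\eps$ converges to the solution of \eqref{eq:eff} locally uniformly.
\end{proof}

\section{Hamiltonians with linear growth}\label{sec:sharp}

The obstruction behind Proposition \ref{prop:sharp} is that a particle in a space-time stationary velocity field need not have an asymptotic speed. This fact is due to Bakhtin and Li \cite{BL}, following Chaika and Krishnan \cite{CK}. We include a short construction, modeled on Ziliotto's multiscale example \cite{Zil}.

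\begin{proof}[Proof of Proposition \ref{prop:sharp}]
For $k\ge1$, let $T_k:=2^k$, and let $c_k:=1$ for odd $k$ and $c_k:=2$ for even $k$. Let $\Pi_k$ be independent Poisson processes on $\R^2$ with intensities $T_k^{-2}$. To each $z\in\Pi_k$ attach the segment $z+[0,T_k](1,c_k)$, said to be of generation $k$. A segment is \emph{retained} if it is at distance greater than 1 from all segments of later generations. Let $S$ be the union of the retained segments of odd generation, and set
\[
c(z):=1+\min\{1,\operatorname{dist}(z,S)\}.
\]
This field is $1$--Lipschitz. It is stationary and ergodic, being a factor of the Poisson processes. On retained segments of generation $k$ it equals $c_k$, so these segments are integral curves of $\dot X=c(t,X)$.

Consider a given segment of generation $k$. The number of later segments within distance 1 of it is a Poisson variable, with mean at most $\sum_{j>k}CT_jT_k/T_j^2=C$. So the segment is retained with probability at least $e^{-C}$.

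Let $I_k:=[0,T_k/10]$ for odd $k$, and $I_k:=[-T_k/10,0]$ for even $k$. Let $E_k$ be the event that some retained segment of generation $k$ starts at a time in $[-T_k/2,0]$ and meets $\{0\}\times I_k$. The admissible starting points form a set of area $T_k^2/20$. Hence $\mathbb P(E_k)\ge(1-e^{-1/20})e^{-C}$ for all $k$.

Let $X$ be the integral curve with $X(0)=0$. Since integral curves do not cross, on $E_k$ the ratio $X(t)/t$ at $t=T_k/2$ is at most $6/5$ if $k$ is odd, and at least $9/5$ if $k$ is even. By Fatou's lemma, each of the events $\{\liminf_tX(t)/t\le6/5\}$ and $\{\limsup_tX(t)/t\ge9/5\}$ has positive probability.

Finally, let $u$ be constant along integral curves, with $u(0,x)=-x$. It is decreasing in $x$ and Lipschitz on strips, and it solves $\partial_tu+c\,\partial_xu=0$ in the viscosity sense. It is therefore the unique solution of $\partial_tu=c|\partial_xu|$ with this datum. If homogenization held, $\eps u(\cdot/\eps)$ would converge almost surely and locally uniformly to $\lambda t-x$, for a constant $\lambda$. Since $u(t,X(t))=0$ and $1\le X(t)/t\le2$, we would get $X(t)/t\to\lambda$ almost surely, a contradiction.
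\end{proof}

\begin{thebibliography}{99}

\bibitem{An} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math., 390 (1988).

\bibitem{ATY} S. N. Armstrong, H. V. Tran, and Y. Yu, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations in one space dimension}, J. Differential Equations, 261 (2016).

\bibitem{BGRS06} C. Bahadoran, H. Guiol, K. Ravishankar, and E. Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab., 34 (2006).

\bibitem{BGRS14} C. Bahadoran, H. Guiol, K. Ravishankar, and E. Saada, \emph{Euler hydrodynamics for attractive particle systems in random environment}, Ann. Inst. Henri Poincar\'e Probab. Stat., 50 (2014).

\bibitem{BL} Y. Bakhtin and L. Li, \emph{Weakly mixing smooth planar vector field without asymptotic directions}, arXiv:1808.05544.

\bibitem{CK} J. Chaika and A. Krishnan, \emph{Stationary coalescing walks on the lattice}, Probab. Theory Related Fields, 175 (2019).

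\bibitem{CIL} M. G. Crandall, H. Ishii, and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc., 27 (1992).

\bibitem{Da} A. Davini, \emph{Stochastic homogenization of a class of quasiconvex and possibly degenerate viscous HJ equations in 1d}, arXiv:2402.17031.

\bibitem{Db} A. Davini, \emph{Stochastic homogenization of quasiconvex degenerate viscous HJ equations in 1d}, arXiv:2402.17795.

\bibitem{Dc} A. Davini, \emph{Stochastic homogenization of nondegenerate viscous HJ equations in 1d}, arXiv:2306.12145.

\bibitem{DK17} A. Davini and E. Kosygina, \emph{Homogenization of viscous and non-viscous HJ equations: a remark and an application}, Calc. Var. Partial Differential Equations, 56 (2017).

\bibitem{DK22} A. Davini and E. Kosygina, \emph{Stochastic homogenization of a class of nonconvex viscous HJ equations in one space dimension}, J. Differential Equations, 333 (2022).

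\bibitem{DKY} A. Davini, E. Kosygina, and A. Yilmaz, \emph{Stochastic homogenization of nonconvex viscous Hamilton-Jacobi equations in one space dimension}, Comm. Partial Differential Equations, 49 (2024).

\bibitem{FFZ} W. M. Feldman, J.-B. Fermanian, and B. Ziliotto, \emph{An example of failure of stochastic homogenization for viscous Hamilton-Jacobi equations without convexity}, arXiv:1905.07295.

\bibitem{FS} W. M. Feldman and P. E. Souganidis, \emph{Homogenization and non-homogenization of certain non-convex Hamilton-Jacobi equations}, J. Math. Pures Appl., 108 (2017).

\bibitem{Gao} H. Gao, \emph{Random homogenization of coercive Hamilton-Jacobi equations in 1d}, Calc. Var. Partial Differential Equations, 55 (2016).

\bibitem{Jin} G. Jin, \emph{Adding viscosity can destroy stochastic homogenization of quasiconvex Hamilton-Jacobi equations}, arXiv:2612.01450.

\bibitem{JST} W. Jing, P. E. Souganidis, and H. V. Tran, \emph{Stochastic homogenization of viscous superquadratic Hamilton-Jacobi equations in dynamic random environment}, Res. Math. Sci., 4 (2017).

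\bibitem{KKS} K. Khanin, D. Khmelev, and A. Sobolevski\u{\i}, \emph{On the velocities of Lagrangian minimizers}, Mosc. Math. J., 5 (2005).

\bibitem{KRV} E. Kosygina, F. Rezakhanlou, and S. R. S. Varadhan, \emph{Stochastic homogenization of Hamilton-Jacobi-Bellman equations}, Comm. Pure Appl. Math., 59 (2006).

\bibitem{KV} E. Kosygina and S. R. S. Varadhan, \emph{Homogenization of Hamilton-Jacobi-Bellman equations with respect to time-space shifts in a stationary ergodic medium}, Comm. Pure Appl. Math., 61 (2008).

\bibitem{KY25} E. Kosygina and A. Yilmaz, \emph{Homogenization of nonconvex viscous Hamilton-Jacobi equations in stationary ergodic media in one dimension}, Nonlinearity, 38 (2025), 075017.

\bibitem{KY26} E. Kosygina and A. Yilmaz, \emph{Loss of quasiconvexity in the periodic homogenization of viscous Hamilton-Jacobi equations}, SIAM J. Math. Anal., 58 (2026).

\bibitem{KYZ} E. Kosygina, A. Yilmaz, and O. Zeitouni, \emph{Homogenization of a class of one-dimensional nonconvex viscous Hamilton-Jacobi equations with random potential}, Comm. Partial Differential Equations, 45 (2020).

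\bibitem{Kr} U. Krengel, \emph{Ergodic Theorems}, de Gruyter, Berlin, 1985.

\bibitem{LSU} O. A. Lady\v{z}enskaja, V. A. Solonnikov, and N. N. Ural'ceva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, Amer. Math. Soc., Providence, 1968.

\bibitem{LS05} P.-L. Lions and P. E. Souganidis, \emph{Homogenization of ``viscous'' Hamilton-Jacobi equations in stationary ergodic media}, Comm. Partial Differential Equations, 30 (2005).

\bibitem{Re} F. Rezakhanlou, \emph{Continuum limit for some growth models II}, Ann. Probab., 29 (2001).

\bibitem{RT} F. Rezakhanlou and J. E. Tarver, \emph{Homogenization for stochastic Hamilton-Jacobi equations}, Arch. Ration. Mech. Anal., 151 (2000).

\bibitem{Sch} R. W. Schwab, \emph{Stochastic homogenization of Hamilton-Jacobi equations in stationary ergodic spatio-temporal media}, Indiana Univ. Math. J., 58 (2009).

\bibitem{Sou99} P. E. Souganidis, \emph{Stochastic homogenization of Hamilton-Jacobi equations and some applications}, Asymptot. Anal., 20 (1999).

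\bibitem{Va} V. S. Varadarajan, \emph{Groups of automorphisms of Borel spaces}, Trans. Amer. Math. Soc., 109 (1963).

\bibitem{Y21} A. Yilmaz, \emph{Stochastic homogenization of a class of quasiconvex viscous Hamilton-Jacobi equations in one space dimension}, J. Differential Equations, 300 (2021).

\bibitem{Zil} B. Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton-Jacobi equations: a counterexample}, Comm. Pure Appl. Math., 70 (2017).

\end{thebibliography}

\end{document}
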